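\documentclass[11pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\K}{\mathcal K}

\begin{document}

\title{Bounded cohomology via the Frobenius endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct primitives in the bounded cohomology of a discrete group from an endomorphism that expands the ordinary homology of its ultrapower. Applying this to Frobenius, we prove that over every field of positive characteristic the bounded cohomology of $\GL_n$ vanishes in degrees $1,\dots,n+1$, and also in degree four if $n=2$. Over a commutative ring of finite stable rank, the stable bounded cohomology vanishes in all positive degrees if and only if the characteristic is positive.
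\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bounded cohomology, brought into geometry by Gromov \cite{Gr} and extended to locally compact groups by Burger and Monod \cite{BM1,Mo1}, is hard to compute for linear groups. Monod conjectured that for semisimple Lie groups it agrees with continuous cohomology \cite{Mo2}. For $\SL_2(\R)$, degree three was settled in \cite{BM2}. Degree four is the first in which one has to produce primitives, and Hartnick and Ott obtained them by solving partial differential equations \cite{HO}; see \cite{Ott,BS} for later work. Over non-archimedean local fields, Monod proved vanishing in all degrees for all algebraic groups \cite{Mo4}, following his work with Bucher on $\SL_2$ \cite{BuM}.

These results suggest that the bounded cohomology of a group of matrices over a commutative ring comes from the archimedean places of the ring. In particular, there should be none in positive characteristic. The methods just mentioned use local compactness, and they reach discrete groups through the theory of lattices \cite{Mo3,Mo4}. They do not apply to a field such as $\mathbb F_p(s,t)$, or to the ring $\mathbb F_p[s,t]$. For general rings there are results in degree two \cite{Mim}, and Kastenholz and Sroka proved that $H^q_b(\GL_n(R);\R)$ stabilizes in $n$ when $R$ has finite stable rank \cite{KS}. This leaves the stable value undetermined. It cannot be read off from the union $\GL(R)$, which is boundedly acyclic for every ring \cite{CFLM}, even for $R=\C$.

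\smallskip

The purpose of this article is to give a construction of primitives that needs neither a topology nor a measure, and to confirm the above expectation in the stable range. All groups are discrete unless stated otherwise.

\begin{theorem}\label{fields}
Let $F$ be any field of positive characteristic. Then
\[
H^q_b(\GL_n(F);\R)=0\qquad\text{for }1\le q\le n+1.
\]
Moreover, $H^4_b(\GL_2(F);\R)=0$.
\end{theorem}

The last assertion is the counterpart of the theorem of Hartnick and Ott. It implies that the five-term equation over $F$ is stable under arbitrary bounded perturbations (Corollary~\ref{fiveterm}). The other classical groups are treated in Proposition~\ref{classical}. For rings we obtain a dichotomy.

\begin{theorem}\label{rings}
Let $R$ be a nonzero commutative ring of finite stable rank $s$.
\begin{enumerate}
\item[(i)] If $R$ has positive characteristic, then $H^q_b(\GL_n(R);\R)=0$ for all $q\ge1$ and $n\ge 2q+s+1$.
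\item[(ii)] If $R$ has characteristic zero, then $H^5_b(\GL_n(R);\R)\ne0$ for all $n\ge3$.
\end{enumerate}
\end{theorem}

A noetherian ring of dimension $d$ has stable rank at most $d+1$. Thus (i) covers all finitely generated commutative rings of positive characteristic. For instance, it applies to $\GL_n(\mathbb F_p[t_1,\dots,t_d])$ for $n\ge2q+d+2$. Part (ii) is a short consequence of Goncharov's bounded cocycle in degree five.

We fall short of proving vanishing in all degrees for a fixed $n$, and our results say nothing new about the continuous bounded cohomology of real Lie groups. For fields, however, the remaining degrees reduce to a question in ordinary homology. Suslin's injectivity conjecture (see \cite{Sah,GKRW}) predicts that
\begin{equation}\label{suslin}
H_j(\GL_n(F);\Q)\longrightarrow H_j(\GL_{n+1}(F);\Q)
\end{equation}
is injective for all $j,n$ and all infinite fields $F$.

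\begin{theorem}\label{conditional}
If Suslin's conjecture holds for the infinite fields of characteristic $p$, then $H^q_b(\GL_n(F);\R)=0$ for all $n,q\ge1$ and all fields $F$ of characteristic $p$.
\end{theorem}

The idea is visible in degree three. Over an algebraically closed field of characteristic $p$, the distribution relations of \cite{DS} imply that solutions of the five-term equation satisfy $f(x^p)=p^2f(x)$. Hence bounded solutions are zero. In general, Frobenius does not increase the norm of a cochain, while by a theorem of Quillen, Hiller and Kratzer it acts on stable homology with eigenvalues $p,p^2,\dots$. On its own, this only shows that bounded classes are exact. We strengthen it to a chain homotopy of finite norm by applying it to an ultrapower of the ring. The primitive is then a convergent power series in Frobenius. The use of uniformly bounded fillings to prove vanishing goes back to Matsumoto and Morita \cite{MM}. Section~\ref{strategy} gives an outline.

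\section{Primitives in bounded cohomology}

\subsection{The bar model}

For a group $\Gamma$, let $C_j(\Gamma)$ be the free abelian group on the set $\Gamma^j$ of $j$-simplices, with boundary
\begin{multline*}
\partial(g_1,\dots,g_j)=(g_2,\dots,g_j)+\sum_{i=1}^{j-1}(-1)^i(g_1,\dots,g_ig_{i+1},\dots,g_j)\\
+(-1)^j(g_1,\dots,g_{j-1}).
\end{multline*}
Note that $\partial=0$ on $C_1(\Gamma)$. We write $|z|$ for the sum of the absolute values of the coefficients of a chain $z$. For an additive map $h$ between chain groups we put $\|h\|=\sup_\sigma|h\sigma|$, where $\sigma$ runs over the simplices.

The bounded cohomology $H^\bullet_b(\Gamma;\R)$ is the cohomology of the complex $\ell^\infty(\Gamma^\bullet)$ with differential $dc=c\circ\partial$. It is unchanged on dividing by an amenable normal subgroup, and it vanishes in positive degrees for amenable groups \cite{Gr,Fr}. An endomorphism $\varphi$ of $\Gamma$ induces a chain map of norm one, again denoted $\varphi$. Its adjoint $\varphi^*$ on bounded cochains has norm at most one.

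\subsection{Primitives}

We call a polynomial $P\in\Z[T]$ \emph{expanding} if it has no zero in the closed unit disc of $\C$. Nonzero constants are expanding, and so are products of expanding polynomials.

\begin{definition}
An \emph{expanding homotopy of length $q$} for $(\Gamma,\varphi)$ consists of an expanding polynomial $P$ and additive maps $h_j\colon C_j(\Gamma)\to C_{j+1}(\Gamma)$ of finite norm, for $0\le j\le q$, such that $h_0=0$ and
\begin{equation}\label{homotopy}
\partial h_j+h_{j-1}\partial=P(\varphi)\quad\text{on }C_j(\Gamma),\qquad 1\le j\le q.
\end{equation}
\end{definition}

The maps $h_j$ are not required to commute with $\varphi$.

\begin{proposition}[Explicit primitives]\label{series}
Let $(P,h_\bullet)$ be an expanding homotopy of length $q$, and write $1/P(T)=\sum_{k\ge0}a_kT^k$. If $c$ is a bounded cocycle of degree $j$, where $1\le j\le q$, then
\[
b=\sum_{k\ge0}a_k\,(\varphi^*)^k(c\circ h_{j-1})
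\]
is a bounded primitive of $c$, and $\|b\|_\infty\le\|h_{j-1}\|\,\|c\|_\infty\sum_k|a_k|$.
\end{proposition}

\begin{proof}
The function $1/P$ is holomorphic on a disc of radius greater than one, so $\sum|a_k|<\infty$. Hence $\sum a_k(\varphi^*)^k$ converges in operator norm, commutes with $d$, and is inverse to $P(\varphi^*)$. Composing \eqref{homotopy} with $c$ and using $c\circ\partial=0$ gives $d(c\circ h_{j-1})=P(\varphi^*)c$. Therefore $db=c$.
\end{proof}

\subsection{Strategy of proof}\label{strategy}

There are three steps.
\begin{enumerate}
\item In Section~\ref{ultra} we show that expanding homotopies exist as soon as $\varphi$ expands the rational homology of an ultrapower of $\Gamma$.
\item In Section~\ref{frob} we verify this for Frobenius. The point is that an ultrapower of $\GL_n(R)$ is the general linear group of another ring of the same kind.
\item In Section~\ref{four} we extend bounded $4$-cocycles from $\GL_2$ to $\GL_3$, by means of an identity for six points in the projective plane.
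\end{enumerate}

\section{Ultraproducts and bounded homotopies}\label{ultra}

\subsection{The vanishing criterion}

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. The ultraproduct of a sequence of pairs $(\Gamma_k,\varphi_k)$ is the group $\prod_k\Gamma_k$ modulo equality for $\omega$-almost all $k$, together with the endomorphism induced by the $\varphi_k$.

\begin{definition}
A pair $(\Gamma,\varphi)$ is \emph{$q$-expanding} if, for $1\le j\le q$, every class in $H_j(\Gamma;\Q)$ is annihilated by $P(\varphi)$ for some expanding polynomial $P$. The polynomial may depend on the class.
\end{definition}

If $z$ is an integral $j$-cycle of such a pair, then $P(\varphi)z$ is an integral boundary for some expanding $P$. Indeed, we may multiply $P$ by a nonzero integer.

\begin{theorem}[Vanishing criterion]\label{criterion}
Let $\K$ be a class of pairs $(\Gamma,\varphi)$ such that the ultraproduct of every sequence in $\K$ is $q$-expanding. Then $H^j_b(\Gamma;\R)=0$ for all $(\Gamma,\varphi)\in\K$ and $1\le j\le q$. More precisely, every bounded $j$-cocycle $c$ has a primitive of norm at most $C\|c\|_\infty$, where $C$ depends only on $\K$ and $q$.
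\end{theorem}

\begin{remark}
The class $\K$ may consist of a single pair, in which case the hypothesis concerns its ultrapower. It is not enough that the pair itself be expanding. A free group of rank two, with the endomorphism that squares both generators, is $q$-expanding for every $q$, but its second bounded cohomology is nonzero.
\end{remark}

The proof rests on the following lemma.

\begin{lemma}[Uniform filling]\label{filling}
Let $\K$ be as in Theorem~\ref{criterion}, let $1\le j\le q$ and let $N\in\mathbb N$. There are an expanding polynomial $Q$ and a number $M$ with the following property. For every $(\Gamma,\varphi)\in\K$ and every cycle $z\in C_j(\Gamma)$ with $|z|\le N$, there is $w\in C_{j+1}(\Gamma)$ with
\[
\partial w=Q(\varphi)z,\qquad |w|\le M.
\]
\end{lemma}

\begin{proof}
Enumerate the expanding polynomials as $P_1,P_2,\dots$. We claim that there is $k$ such that every cycle $z$ as in the statement satisfies $P_i(\varphi)z=\partial w$ for some $i\le k$ and some $w$ with $|w|\le k$.

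Suppose not, and choose a counterexample $z_k\in C_j(\Gamma_k)$ for every $k$. Write $z_k$ as a sum of at most $N$ simplices with signs. The number of terms and their signs are constant for $\omega$-almost all $k$. So the $z_k$ define a chain $z$ of the ultraproduct $(\Gamma_\omega,\varphi_\omega)$.

Whether a finite signed sum of simplices vanishes depends only on which of its simplices coincide. Consequently, such a sum vanishes in $C_\bullet(\Gamma_\omega)$ if and only if the corresponding sums vanish in $C_\bullet(\Gamma_k)$ for $\omega$-almost all $k$. In particular $z$ is a cycle. By hypothesis, $P_i(\varphi_\omega)z=\partial w$ for some $i$ and some integral chain $w$. Representing the simplices of $w$ by sequences, we obtain chains $w_k$ with $|w_k|\le|w|$ such that $P_i(\varphi_k)z_k=\partial w_k$ for $\omega$-almost all $k$. Any such $k\ge\max(i,|w|)$ contradicts the choice of $z_k$. This proves the claim.

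Now put $Q=P_1\cdots P_k$. If $P_i(\varphi)z=\partial w$ as in the claim, then $Q(\varphi)z$ is the boundary of $(Q/P_i)(\varphi)w$. The norm of this chain is at most $k$ times the sum of the absolute values of the coefficients of $Q/P_i$.
\end{proof}

\subsection{Construction of the homotopy}

\begin{proof}[Proof of Theorem~\ref{criterion}]
We construct expanding homotopies of length $j=0,\dots,q$ by induction. The polynomial and the bounds on the norms will be the same for all members of $\K$. For $j=0$ take $P=1$.

Suppose that $P$ and $h_0,\dots,h_{j-1}$ have been found. For a $j$-simplex $\sigma$ put
\[
z_\sigma=P(\varphi)\sigma-h_{j-1}\partial\sigma.
\]
This is a cycle. For $j=1$ this is because every $1$-chain is a cycle. For $j\ge2$ it follows from \eqref{homotopy} in degree $j-1$, which gives $\partial h_{j-1}\partial\sigma=P(\varphi)\partial\sigma$.

The norms $|z_\sigma|$ are bounded independently of $\sigma$ and of the pair. Lemma~\ref{filling} therefore provides an expanding polynomial $Q$ and uniformly bounded chains $w_\sigma$ with $\partial w_\sigma=Q(\varphi)z_\sigma$. Define
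\[
P'=QP,\qquad h'_i=Q(\varphi)\circ h_i\ \ (i<j),\qquad h'_j\sigma=w_\sigma.
\]
Since $Q(\varphi)$ is a chain map, \eqref{homotopy} holds for $(P',h'_\bullet)$ in degrees less than $j$. In degree $j$ we have
\[
\partial h'_j\sigma+h'_{j-1}\partial\sigma=Q(\varphi)\bigl(z_\sigma+h_{j-1}\partial\sigma\bigr)=P'(\varphi)\sigma.
\]
This completes the induction, and Proposition~\ref{series} gives the theorem.
\end{proof}

\section{The action of Frobenius on homology}\label{frob}

\subsection{Weights}

A commutative ring $R$ of squarefree characteristic $m\ge2$ is a product of $\mathbb F_p$-algebras $R_p$, one for each prime $p$ dividing $m$. Its \emph{Frobenius endomorphism} $\varphi$ acts on $R_p$ by $x\mapsto x^p$. It acts entrywise on $\GL_n(R)$ and on $\GL(R)=\bigcup_n\GL_n(R)$.

We use three standard facts about a commutative ring $R$ \cite{Hi,Kr,So}; see also \cite[Ch.~IV, \S5]{We}.
\begin{enumerate}
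\item[(K1)] The space $B\GL(R)^+$ is a connected H-space with the homology of $\GL(R)$. Hence, by the Milnor--Moore theorem, $H_\bullet(\GL(R);\Q)$ is the free graded-commutative algebra on $\bigoplus_{j\ge1}K_j(R)\otimes\Q$, naturally in $R$.
\item[(K2)] For $j\ge1$ there is a decomposition $K_j(R)\otimes\Q=\bigoplus_{w\ge1}K_j^{(w)}(R)$ such that the Adams operation $\psi^k$ acts on $K_j^{(w)}(R)$ by $k^w$.
\item[(K3)] If $R$ is an $\mathbb F_p$-algebra, then Frobenius acts on $K_j(R)$ as $\psi^p$ for $j\ge1$.
\end{enumerate}

\begin{lemma}\label{weights}
Let $R$ be a commutative ring of squarefree characteristic $m\ge2$. Let $\Gamma\subset\GL(R)$ be a subgroup with $\varphi(\Gamma)\subset\Gamma$. If $H_j(\Gamma;\Q)\to H_j(\GL(R);\Q)$ is injective for $1\le j\le q$, then $(\Gamma,\varphi)$ is $q$-expanding.
\end{lemma}

\begin{proof}
We have $K_j(R)=\bigoplus_pK_j(R_p)$. By (K2) and (K3), the space $K_j(R)\otimes\Q$ is spanned by eigenvectors of $\varphi$ whose eigenvalues are integers $\ge2$, for every $j\ge1$. By (K1) the same holds for $H_j(\GL(R);\Q)$. Thus every class in this space is annihilated by a finite product of factors $\varphi-a$ with integers $a\ge2$. The corresponding polynomial is expanding. The property passes to invariant subspaces.
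\end{proof}

\subsection{Stability}

A commutative ring has \emph{stable rank at most $s$} if, whenever $a_0,\dots,a_s$ generate the unit ideal, there are $t_1,\dots,t_s$ such that $a_1+t_1a_0,\dots,a_s+t_sa_0$ generate the unit ideal. This condition passes to quotients. It is expressed by a first-order sentence, so it also passes to ultraproducts.

We quote the following results on ordinary homology.
\begin{enumerate}
\item[(S1)] For an infinite field $F$, the map \eqref{suslin} is bijective if $j\le n$ \cite{Su,NS}.
\item[(S2)] For an infinite field $F$, the map \eqref{suslin} is injective if $j=n+1$ \cite{GKRW}. The case $n=3$, which is used in Section~\ref{four}, was proved earlier in \cite{Mi}.
\item[(S3)] If $R$ has stable rank at most $s$, then $H_j(\GL_n(R);\Z)\to H_j(\GL_{n+1}(R);\Z)$ is bijective for $n\ge2j+s+1$. This is a weak form of the main result of \cite{vdK}.
\end{enumerate}

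\subsection{Vanishing in the stable range}

For any sequence of commutative rings $R_k$, the ultraproduct of the groups $\GL_n(R_k)$ is $\GL_n(R_\omega)$, where $R_\omega$ is the ultraproduct of the rings. If all $R_k$ have the same squarefree characteristic $m\ge2$, then so does $R_\omega$, and the ultraproduct of the Frobenius endomorphisms is the Frobenius endomorphism of $R_\omega$.

\begin{proof}[Proof of Theorem~\ref{conditional} and of the first assertion of Theorem~\ref{fields}]
Fix $p$ and $n$. Let $\K$ be the class of all pairs $(\GL_n(F),\varphi)$ with $F$ a field of characteristic $p$. This class is closed under ultraproducts.

If $F$ is finite, then $\GL_n(F)$ has no rational homology in positive degrees. If $F$ is infinite, then by (S1) and (S2) the map $H_j(\GL_n(F);\Q)\to H_j(\GL(F);\Q)$ is injective for $j\le n+1$. Under Suslin's conjecture it is injective for all $j$. By Lemma~\ref{weights}, every member of $\K$ is therefore $(n+1)$-expanding, and under the conjecture it is $q$-expanding for all $q$. Now apply Theorem~\ref{criterion}.
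\end{proof}

The proof also shows that for $q\le n+1$ the norm of the primitive is controlled by a constant that depends only on $p$ and $n$.

\begin{proof}[Proof of Theorem~\ref{rings}\,(i)]
Let $m$ be the product of the primes dividing the characteristic of $R$. The ideal $mR$ is nilpotent. Hence $\GL_n(R)\to\GL_n(R/mR)$ is surjective with nilpotent kernel, and the two groups have the same bounded cohomology. So we may assume that $R$ has squarefree characteristic.

The ultrapower $R_\omega$ has stable rank at most $s$. If $n\ge2q+s+1$, then $(\GL_n(R_\omega),\varphi)$ is $q$-expanding by (S3) and Lemma~\ref{weights}. Theorem~\ref{criterion} applies to the class whose only member is $(\GL_n(R),\varphi)$.
\end{proof}

Part (ii) is proved in the appendix. The same argument handles other classical groups; we do not optimize the range.

\begin{proposition}\label{classical}
Let $F$ be a field of characteristic $p>0$. Let $G_n$ be $\SL_n$ or, if $p$ is odd, one of $\mathrm{Sp}_{2n}$ and $\mathrm O_{n,n}$. Then $H^q_b(G_n(F);\R)=0$ for $q\ge1$ and $n\ge2q+4$.
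\end{proposition}

\begin{proof}
As before, it suffices to show that $H_j(G_n(F);\Q)$ injects into $H_j(\GL(F);\Q)$ for $j\le q$ and for every field $F$ of characteristic $p$. The map $H_j(G_n(F);\Z)\to H_j(G_\infty(F);\Z)$ is bijective for $n\ge2j+4$ \cite{vdK,MvdK}. The map $BG_\infty(F)^+\to B\GL(F)^+$ is a map of connected H-spaces. By the Milnor--Moore theorem it is injective on rational homology if it is so on rational homotopy.

For $\SL$, the homotopy groups of the source are the groups $K_j(F)$ with $j\ge2$, and injectivity is clear. In the other two cases they are Hermitian $K$-groups. After inverting $2$, these split as the sum of an eigenspace of the duality on $K_j(F)$ and a Witt group, and the forgetful map is injective on the first summand \cite{Ka}. The Witt groups are modules over the finite ring $W(\mathbb F_p)$, so they vanish rationally.
\end{proof}

\section{Degree four}\label{four}

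It remains to prove the last assertion of Theorem~\ref{fields}. It is trivial for finite fields, and we already know that $H^4_b(\GL_3(F);\R)=0$ in positive characteristic. So it suffices to prove the following statement, which holds in every characteristic.

\begin{proposition}\label{extension}
Let $F$ be an infinite field. If $H^4_b(\GL_3(F);\R)=0$, then $H^4_b(\GL_2(F);\R)=0$.
\end{proposition}

\subsection{Configuration models}

In this section cochains are homogeneous, with differential
\[
d\alpha(x_0,\dots,x_k)=\sum_i(-1)^i\alpha(x_0,\dots,\widehat{x_i},\dots,x_k).
\]
If a group $\Gamma$ acts on a set $S$ with solvable stabilizers, then its bounded cohomology is computed by the bounded invariant functions on the powers of $S$, and also by the alternating ones \cite[Ch.~4]{Fr}.

One may also restrict to generic tuples, by the following standard argument (compare \cite{MN}). Suppose we are given a $\Gamma$-invariant family of \emph{admissible} tuples, closed under deleting entries. Suppose that for any finitely many admissible tuples there is $y\in S$ that can be prefixed to each of them to give an admissible tuple. Then there is an ultrafilter on $S$ containing, for each admissible $x$, the set of all $y$ such that $(y,x)$ is admissible. The formula $\alpha\mapsto\lim_y\alpha(y,\cdot)$ defines a contracting homotopy of norm one. So the bounded functions on admissible tuples form a strong resolution of $\R$ by relatively injective modules. Their invariants compute $H^\bullet_b(\Gamma;\R)$, and restriction from all tuples to admissible tuples is an isomorphism in cohomology.

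For an infinite field $F$ we use this in two cases:
\begin{itemize}
\item $\GL_2(F)$ acts on $\PP^1(F)$, and a tuple is admissible if its entries are distinct.
\item $\GL_3(F)$ acts on the flags $(x,\ell)$, where $x$ is a point on a line $\ell$ in $\PP^2(F)$. A tuple of flags is admissible if its points are \emph{in general position}, that is, distinct with no three collinear.
\end{itemize}

\subsection{An identity for six points}

Fix a bounded, alternating, $\GL_2(F)$-invariant cocycle $c$ on $\PP^1(F)^5$. It vanishes on tuples with a repeated entry. By invariance it can be evaluated on five points of any curve isomorphic to $\PP^1$ over $F$, such as a line $L$ or a smooth conic $Q$ with a rational point. We then write $c_L$ or $c_Q$.

The lines through a point $x\in\PP^2(F)$ also form a projective line. We write $c(x\,|\,y_0,\dots,y_4)$ for the value of $c$ on the lines $xy_0,\dots,xy_4$, and we allow a line through $x$ in place of any $y_i$. If $x$ lies on a smooth conic $Q$, then projection from $x$ identifies $Q$ with this pencil. Under this identification $x$ itself corresponds to the tangent line at $x$.

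On tuples of distinct points of $\PP^2(F)$ define
\[
A(x_0,\dots,x_5)=\sum_{i=0}^5(-1)^i\,c(x_i\,|\,x_0,\dots,\widehat{x_i},\dots,x_5).
\]
If $x_0,\dots,x_4$ are in general position, they lie on a unique smooth conic $Q$, and we put
\[
B(x_0,\dots,x_4)=c_Q(x_0,\dots,x_4).
\]
If three of them are collinear, we put $B(x_0,\dots,x_4)=0$. Both $A$ and $B$ are bounded, alternating and $\GL_3(F)$-invariant.

The next lemma is a relative of Goncharov's duality theorem for configurations of six points, and the reduction by adjoining intersection points is modelled on his work \cite{Go2}. Duality plays a similar role in ordinary homology in \cite{KRS}.

\begin{lemma}[Six-point identity]\label{six}
On six points in general position, $A+dB=0$.
\end{lemma}

\begin{proof}
Put $\Phi=A+dB$. This is an alternating function on sextuples of distinct points. In $dA(x_0,\dots,x_6)$, the terms with centre of projection $x_i$ add up to
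\[
-(-1)^i\,(dc)(x_i\,|\,x_0,\dots,\widehat{x_i},\dots,x_6)=0.
\]
Hence $d\Phi=0$ on septuples of distinct points. We show that $\Phi$ vanishes on four types of sextuples in turn.

\smallskip
\emph{Type 1: $x_0,\dots,x_3$ lie on a line $L$, and $x_4,x_5\notin L$.}
Any five of the points include three collinear ones, so $dB=0$. The terms of $A$ with $i\le3$ have repeated entries. The two remaining terms have opposite signs. Projecting onto $L$ shows that both involve $c_L(x_0,\dots,x_3,u)$, where $u=L\cap x_4x_5$. Hence $\Phi=0$.

\smallskip
\emph{Type 2: the sextuple is $(y,z,a,a',e,e')$, where $y,a,a'$ lie on a line $L$, the points $y,e,e'$ lie on a line $L'\ne L$, and $z\notin L\cup L'$.}
Only one term of $A$ and one term of $dB$ can be nonzero, and
\[
\Phi=-c(z\,|\,y,a,a',e,e')+B(z,a,a',e,e').
\]
If three of $z,a,a',e,e'$ are collinear, then they are $z$, a point of $L$ and a point of $L'$. In that case both terms vanish.

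Otherwise these five points lie on a smooth conic $Q=\{\mathfrak q=0\}$. The point $y$ is not on $Q$, because $L$ meets $Q$ in $a$ and $a'$. Let $\langle\cdot,\cdot\rangle$ be the polar form of $\mathfrak q$, and use the same letters for points and representing vectors. The reflection
\[
\tau(v)=v-\frac{\langle v,y\rangle}{\mathfrak q(y)}\,y
\]
is defined in every characteristic. It preserves $Q$ and every line through $y$. It fixes a point of $Q$ exactly when the tangent at that point passes through $y$. Hence $\tau$ exchanges $a$ with $a'$ and $e$ with $e'$. Moreover, projection from $z$ sends $\tau(z)\in Q$ to the line $zy$, also when $\tau(z)=z$. Therefore
\[
c(z\,|\,y,a,a',e,e')=c_Q(\tau(z),a,a',e,e')=c_Q(z,a',a,e',e)=B(z,a,a',e,e').
\]
Thus $\Phi=0$.

\smallskip
\emph{Type 3: $x_0,x_1,x_2$ lie on a line $L$, and $x_3,x_4,x_5\notin L$.}
Let $y=L\cap x_3x_4$. If $y$ is one of $x_0,x_1,x_2$, then after reordering the sextuple is of type 1 or 2, according to whether or not $x_5$ lies on $x_3x_4$. Otherwise $y,x_0,\dots,x_5$ are distinct, and $d\Phi=0$ gives
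\begin{equation}\label{cone}
\Phi(x_0,\dots,x_5)=\sum_{i=0}^5(-1)^i\,\Phi(y,x_0,\dots,\widehat{x_i},\dots,x_5).
\end{equation}
Up to order, the sextuples on the right are of type 1 or 2 for $i\le2$, and of type 1 for $i\ge3$. So $\Phi=0$.

\smallskip
\emph{Type 4: the points are in general position.}
The point $y=x_0x_1\cap x_2x_3$ differs from all the $x_i$, so \eqref{cone} holds. Each sextuple on the right contains one of the collinear triples $(y,x_0,x_1)$ and $(y,x_2,x_3)$. The line through that triple contains no further $x_j$. So each of these sextuples is of type 3 up to order.
\end{proof}

\subsection{Extension to flags}

The sum $S$ below is the degree four analogue of the cocycle on flags used in degree three by Goncharov \cite{Go1} and by Bucher, Burger and Iozzi \cite{BBI}. In degree four it is no longer a cocycle, and Lemma~\ref{six} supplies the correction term.

\begin{proof}[Proof of Proposition~\ref{extension}]
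Let $c$ be as above. On admissible quintuples of flags $f_i=(x_i,\ell_i)$ define
\[
S(f_0,\dots,f_4)=\sum_{i=0}^4c(x_i\,|\,x_0,\dots,x_{i-1},\ell_i,x_{i+1},\dots,x_4).
\]
Consider $dS(f_0,\dots,f_5)$. The terms with centre $x_i$ are those of
\[
(dc)(x_i\,|\,x_0,\dots,x_{i-1},\ell_i,x_{i+1},\dots,x_5)=0,
\]
except for the one in which $\ell_i$ is omitted. They therefore add up to $-(-1)^ic(x_i\,|\,x_0,\dots,\widehat{x_i},\dots,x_5)$. Summing over $i$ and using Lemma~\ref{six}, we obtain $dS=-A=dB$.

Thus $S-B$ is a bounded $\GL_3(F)$-invariant cocycle on admissible tuples of flags. By hypothesis, $S-B=d\beta$ for some bounded invariant function $\beta$ on admissible quadruples.

Embed $\PP^1$ as a smooth conic by $[s:t]\mapsto[s^2:st:t^2]$. For $x\in\PP^1(F)$, let $f(x)$ be the flag consisting of the image of $x$ and the tangent line there. The map $f$ is equivariant for the corresponding homomorphism $\GL_2(F)\to\GL_3(F)$. It sends tuples of distinct points to admissible tuples.

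On such tuples, each of the five terms of $f^*S$ equals $c$, and so does $f^*B$. Hence
\[
4c=f^*(S-B)=d(f^*\beta)
\]
on quintuples of distinct points. The function $f^*\beta$ is bounded and $\GL_2(F)$-invariant, so the class of $c$ is zero.
\end{proof}

This completes the proof of Theorem~\ref{fields}. We record its consequence for the five-term equation. For a function $u\colon F\setminus\{0,1\}\to\R$ and $x\ne y$ in its domain, put
\[
Du(x,y)=u(x)-u(y)+u\Bigl(\frac yx\Bigr)-u\Bigl(\frac{1-x^{-1}}{1-y^{-1}}\Bigr)+u\Bigl(\frac{1-x}{1-y}\Bigr).
\]

\begin{corollary}\label{fiveterm}
Let $F$ be an infinite field of positive characteristic. If $Du$ is bounded, then there is a unique $v$ such that $Dv=0$ and $u-v$ is bounded.
\end{corollary}

\begin{proof}
The cross-ratio identifies functions on $F\setminus\{0,1\}$ with invariant functions on quadruples of distinct points of $\PP^1(F)$, and it identifies $D$ with $d$. If $Du$ is bounded, it is a bounded $4$-cocycle. By Theorem~\ref{fields} we have $Du=Db$ with $b$ bounded, and we take $v=u-b$.

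Invariant functions on triples of distinct points are constant, so their coboundary is zero. Hence the space of bounded solutions of $Dv=0$ is $H^3_b(\GL_2(F);\R)$, which vanishes by Theorem~\ref{fields}. This gives uniqueness.
\end{proof}

\appendix

\section{Characteristic zero}

We prove Theorem~\ref{rings}\,(ii). Let $n\ge3$. Goncharov represented the Borel class in $H^5_c(\GL_n(\C);\R)$ by a measurable cocycle that is a finite sum of values of the single-valued trilogarithm \cite{Go1,Go2}. This cocycle is bounded. So the Borel class has a continuous bounded representative $\beta$.

The restriction of the Borel class to $\SL_n(\R)$ is nonzero. Indeed, it corresponds to a nonzero multiple of the invariant form obtained by alternating $\operatorname{tr}(X_1\cdots X_5)$, and this form does not vanish on real symmetric matrices when $n\ge3$. Restriction from a group to a lattice is injective in continuous bounded cohomology \cite[Prop.~8.6.2]{Mo1}. Hence $\beta$ restricts to a nonzero class in $H^5_b(\SL_n(\Z);\R)$.

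Now let $R$ have characteristic zero. Then $R\otimes\Q\ne0$, so $R$ maps to a field of characteristic zero. That field embeds in an ultrapower $\C^*$ of $\C$ over a sufficiently large index set. Taking limits of the values of $\beta$ along the ultrafilter gives a bounded cocycle on $\GL_n(\C^*)$. Its pullback to $\GL_n(R)$ agrees with $\beta$ on $\SL_n(\Z)$, and therefore defines a nonzero class. \qed

\begin{thebibliography}{99}

\bibitem{BBI} M. Bucher, M. Burger and A. Iozzi, \emph{The bounded Borel class and 3-manifold groups}, Duke Math. J. 167 (2018).

\bibitem{BuM} M. Bucher and N. Monod, \emph{The bounded cohomology of $\SL_2$ over local fields and $S$-arithmetic groups}, Int. Math. Res. Not. (2019).

\bibitem{BS} M. Bucher and A. Savini, \emph{Continuous cochains on Furstenberg boundaries and injectivity of the comparison map}, arXiv:2510.05333.

\bibitem{BM1} M. Burger and N. Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. 1 (1999).

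\bibitem{BM2} M. Burger and N. Monod, \emph{On and around the bounded cohomology of $\SL_2$}, in: Rigidity in dynamics and geometry, Springer, 2002.

\bibitem{CFLM} C. Campagnolo, F. Fournier-Facio, Y. Lodha and M. Moraschini, \emph{An algebraic criterion for the vanishing of bounded cohomology}, preprint.

\bibitem{DS} J. L. Dupont and C.-H. Sah, \emph{Scissors congruences II}, J. Pure Appl. Algebra 25 (1982).

\bibitem{Fr} R. Frigerio, \emph{Bounded cohomology of discrete groups}, Math. Surveys Monogr. 227, Amer. Math. Soc., 2017.

\bibitem{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.

\bibitem{Go1} A. B. Goncharov, \emph{Explicit construction of characteristic classes}, Adv. Soviet Math. 16 (1993).

\bibitem{Go2} A. B. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).

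\bibitem{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem{HO} T. Hartnick and A. Ott, \emph{Bounded cohomology via partial differential equations, I}, Geom. Topol. 19 (2015).

\bibitem{Hi} H. Hiller, \emph{$\lambda$-rings and algebraic $K$-theory}, J. Pure Appl. Algebra 20 (1981).

\bibitem{vdK} W. van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. 60 (1980).

\bibitem{Ka} M. Karoubi, \emph{Th\'eorie de Quillen et homologie du groupe orthogonal}, Ann. of Math. 112 (1980).

\bibitem{KS} T. Kastenholz and R. J. Sroka, \emph{Simplicial bounded cohomology and stability}, arXiv:2309.05024.

\bibitem{Kr} C. Kratzer, \emph{$\lambda$-structure en $K$-th\'eorie alg\'ebrique}, Comment. Math. Helv. 55 (1980).

\bibitem{KRS} A. Kupers, D. Rudenko and I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, preprint.

\bibitem{MM} S. Matsumoto and S. Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. 94 (1985).

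\bibitem{Mim} M. Mimura, \emph{Fixed point properties and second bounded cohomology of universal lattices on Banach spaces}, J. Reine Angew. Math. 653 (2011).

\bibitem{Mi} B. Mirzaii, \emph{Homology of $\GL_n$: injectivity conjecture for $\GL_4$}, Math. Ann. 340 (2008).

\bibitem{MvdK} B. Mirzaii and W. van der Kallen, \emph{Homology stability for unitary groups}, Doc. Math. 7 (2002).

\bibitem{Mo1} N. Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem{Mo2} N. Monod, \emph{An invitation to bounded cohomology}, Proceedings of the ICM 2006, Vol. II.

\bibitem{Mo3} N. Monod, \emph{On the bounded cohomology of semi-simple groups, $S$-arithmetic groups and products}, J. Reine Angew. Math. 640 (2010).

\bibitem{Mo4} N. Monod, \emph{Flatmates and the bounded cohomology of algebraic groups}, arXiv:2407.01709.

\bibitem{MN} N. Monod and S. Nariman, \emph{Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups}, Invent. Math. 232 (2023).

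\bibitem{NS} Yu. P. Nesterenko and A. A. Suslin, \emph{Homology of the full linear group over a local ring, and Milnor's $K$-theory}, Math. USSR-Izv. 34 (1990).

\bibitem{Ott} A. Ott, \emph{Transgression in bounded cohomology and a conjecture of Monod}, arXiv:1811.07558.

\bibitem{Sah} C.-H. Sah, \emph{Homology of classical Lie groups made discrete III}, J. Pure Appl. Algebra 56 (1989).

\bibitem{So} C. Soul\'e, \emph{Op\'erations en $K$-th\'eorie alg\'ebrique}, Canad. J. Math. 37 (1985).

\bibitem{Su} A. A. Suslin, \emph{Homology of $\GL_n$, characteristic classes and Milnor $K$-theory}, Lecture Notes in Math. 1046, Springer, 1984.

\bibitem{We} C. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
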